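\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bfm{{\mathbf m}}\def\bfs{{\mathbf s}}\def\bfu{{\mathbf u}}\def\bfz{{\mathbf z}}
\def\calA{{\mathcal A}}\def\calC{{\mathcal C}}\def\calL{{\mathcal L}}
\def\calM{{\mathcal M}}\def\calP{{\mathcal P}}
\def\dbC{{\mathbb C}}\def\dbE{{\mathbb E}}\def\dbF{{\mathbb F}}\def\dbP{{\mathbb P}}
\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\alp{{\alpha}}\def\bet{{\beta}}\def\gam{{\gamma}}\def\Gam{{\Gamma}}
\def\del{{\delta}}\def\tet{{\theta}}\def\sig{{\sigma}}\def\ome{{\omega}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}
\title[A near-linear incidence theorem]{A near-linear incidence theorem and the sum-product conjecture}
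\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove that $n$ points and $n$ lines, with slopes in a multiplicative group of rank $r$, have at most $C(\eps)^{r+1}n^{1+\eps}$ incidences. It follows that the Erd\H os-Szemer\'edi exponent $2$, which fails over the real numbers in general, is correct whenever the multiplicative structure has sublogarithmic rank.
\end{abstract}
\maketitle

\section{Introduction}
Erd\H os and Szemer\'edi \cite{ES} conjectured that a finite set of numbers must have either almost as many sums, or almost as many products, as it has pairs of elements. Write $A+B$ and $A\cdot B$ for the sum set and product set of $A$ and $B$. The assertion is then that, for each $\eps>0$ and all large finite sets $A$, one has
\begin{equation}\label{1.1}
\max\{|A+A|,|A\cdot A|\}\ge |A|^{2-\eps}.
\end{equation}
Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} have recently shown that this is false for real numbers. According to Jia and Shen \cite{JS}, the true exponent over $\dbR$ lies between $1.338$ and $1.898$.

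The counterexamples descend from the set
\begin{equation}\label{1.2}
A=\{(2m-1)2^n:1\le m\le N^{2/3},\ 1\le n\le N^{1/3}\},
\end{equation}
which Balog and Wooley \cite[\S2]{BW} introduced to limit the strength of their low-energy decomposition theorem. Every subset comprising half of this set has additive and multiplicative energy $\gg N^{7/3}$. In \cite{BSSZ}, the powers of $2$ are replaced by units in a number field of degree comparable to $\log |A|$. One would like to know whether a group of such large rank is essential, or whether a cleverer use of geometric progressions, roots of unity or radicals might also defeat (\ref{1.1}).

We show that large rank is essential. By the {\it rank} of a subgroup $\Gam$ of $\dbC^\times$, which need not be finitely generated, we mean the dimension of $\Gam\otimes\dbQ$. Let $r_{A+B}(s)$ denote the number of pairs $(a,b)\in A\times B$ with $a+b=s$.

\begin{theorem}\label{theorem1.1}
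For each $\eps>0$ there is a number $C=C(\eps)$ with the following property. Let $A$, $B$ and $G$ be non-empty finite subsets of $\dbC$, with $G$ contained in a subgroup of $\dbC^\times$ of rank $r$, and put $\Lambda=C^{r+1}(|A||B||G|)^\eps$. Then $r_{A+B}(a+b)\le \Lambda$ for all but at most $\Lambda|B||A\cdot G|/|G|$ of the pairs $(a,b)\in A\times B$. In particular,
\begin{equation}\label{1.3}
\max\left\{\frac{|A+B|}{|B|},\frac{|A\cdot G|}{|G|}\right\}\ge \frac{|A|}{2\Lambda}.
\end{equation}
\end{theorem}

The sets $A$ and $B$ here are arbitrary. For instance, if $G$ is a geometric progression of length $|A|$, then $\max\{|A+A|,|A\cdot G|\}\gg_\eps |A|^{2-\eps}$. The first assertion of the theorem is a low-energy decomposition, of the pairs rather than of the elements. Applied to (\ref{1.2}), it shows that the additive energy falls to $N^{2+o(1)}$ once $N^{5/3+o(1)}$ pairs are removed. The pairs sharing a value of $n$ show that the exponent $5/3$ cannot be lowered.

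The dependence on the rank is also of the correct shape. The sets of \cite{BSSZ} have the form $A=G\cdot P$, where $G$ lies in a group of rank $O(\log|A|)$, and with $B=A$ both quotients in (\ref{1.3}) are at most $|A|^{1-c}$ for some fixed $c>0$. Hence, when $\eps$ is small, one cannot replace $C^{r+1}$ by $e^{o(r)}$.

To obtain a statement about $A\cdot A$, let $\mu(A,\Gam)$ be the largest number of ways in which an element of $\dbC^\times/\Gam$ is an ordered product of two cosets meeting $A$. This measures the multiplicative structure of $A$ that $\Gam$ fails to explain.

\begin{theorem}\label{theorem1.2}
For each $\eps>0$ there is a number $C=C(\eps)$ such that, whenever $A\subset\dbC^\times$ is finite and $\Gam\subset\dbC^\times$ is a group of rank $r$, one has
$$\max\{|A+A|,\ \mu(A,\Gam)|A\cdot A|\}\ge C^{-r-1}|A|^{2-\eps}.$$
\end{theorem}

Thus, in any large counterexample to (\ref{1.1}), the quantity $\mu(A,\Gam)$ exceeds a fixed power of $|A|$ for every group $\Gam$ of rank at most $c(\eps)\log|A|$.

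Groups of small rank have previously entered the subject through the subspace theorem. Following Chang \cite{Cha2006}, Mudgal \cite{Mud} combined that theorem with the work of Gowers, Green, Manners and Tao \cite{GGMT} to show that $|A+A|\gg |A|^{2-\eps}$ when $|A\cdot A|\le |A|^{1+\del}$ and $\del$ is small. This approach needs $A$ to meet very few cosets of $\Gam$, and it weakens as their number grows, as may be seen in \cite{ABP,HRSZ}. In our theorems the number of cosets plays no role.

Both theorems follow, by the construction of Elekes \cite{Ele}, from an incidence estimate that is the main result of this paper. Write $I(\calP,\calL)$ for the number of incidences between a finite set of points $\calP$ and a finite set of lines $\calL$ in $\dbC^2$. In \S4 we prove the following.

\begin{theorem}\label{theorem1.3}
For each $\eps>0$ there is a number $C=C(\eps)$ such that, whenever the slopes of the lines of $\calL$ lie in a subgroup of $\dbC^\times$ of rank $r$, one has
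$$I(\calP,\calL)\le C^{r+1}(|\calP|+|\calL|)^{1+\eps}.$$
\end{theorem}

The Szemer\'edi-Trotter theorem \cite{ST} has the exponent $4/3$, and this is attained with slopes in an arithmetic progression. For slopes in a geometric progression, the exponent drops to $1+\eps$. Also, the map $(x,y)\mapsto(x+iy,x-iy)$ takes a real line of inclination $\tet$ into a line of slope $e^{-2i\tet}$. So $n$ points and $n$ lines in $\dbR^2$ have $O_\eps(n^{1+\eps})$ incidences whenever the inclinations are rational multiples of $\pi$, or lie in any one arithmetic progression.

The closest precedents are the bounds for unit distances with restricted directions due to Schwartz, Solymosi and de Zeeuw \cite{SSZ} and Schwartz \cite{Sch}. There, a closed path gives a linear equation in the directions with fixed coefficients, to which Mann's theorem or the subspace theorem applies. For lines, the coefficients are the lengths of the steps, and these vary with the path. We use neither theorem. Instead we reduce to the next result, proved in \S3, in which $h$ denotes the absolute logarithmic Weil height.

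\begin{theorem}\label{theorem1.4}
For each $\eps>0$ there are positive numbers $\del$ and $C$ such that, whenever the slopes of the lines of $\calL$ are non-zero algebraic numbers $\gam$ with $h(\gam)\le\del$, one has $I(\calP,\calL)\le C(|\calP|+|\calL|)^{1+\eps}$.
\end{theorem}

The idea is to view a random walk in the configuration through all complex embeddings at once. The walk ends near its initial line in those embeddings for which its slopes nearly coincide, but not in those for which some of the slopes are negated. By equidistribution, this allows one to recover the slopes from the two ends of the walk. There are too many walks for this to be possible, unless the incidences are few.

As a further application, in \S5 we obtain a conclusion that makes no reference to rank. Write $mA$ for the $m$-fold sum set of $A$.

\begin{theorem}\label{theorem1.5}
For each $\eps>0$ and $m\ge2$ there is a number $\del>0$ with the following property. Let $A$ and $Y$ be finite subsets of $\dbC^\times$, with $|A|$ large in terms of $\eps$ and $m$. If $|Y|\ge|A|^\eps$ and $|A\cdot Y|\le|A|^{1+\del}$, then $|mA|\ge|A|^{m-\eps}$.
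\end{theorem}

The case $Y=A$, $m=2$ is the few products, many sums theorem mentioned above. In the asymmetric sum-product estimates of Shkredov \cite{Shk}, the sum set gains a power of the size of the smaller set. Here it is essentially as large as it can be, even when $|Y|$ is a tiny power of $|A|$.

Our estimates become trivial once the rank is a large multiple of $\log|A|$. They do not settle (\ref{1.1}) for arbitrary sets of integers, and they do not determine the decomposition exponent of \cite[Theorem 1.2]{BW}.

Throughout, we suppose that $0<\eps\le1$, as we may. The symbols $\dbP$ and $\dbE$ denote probability and expectation, and $\dbT$ is the unit circle with its uniform probability measure.

\section{Extremal configurations}
A {\it configuration} $\calC=(\calP,\calL)$ consists of finitely many points, and finitely many lines $y=\gam x+b$ with $\gam\ne0$. We put $v=|\calP|+|\calL|$ and $e=I(\calP,\calL)$, and call $D(\calC)=e/v^{1+\eps}$ the {\it density} of $\calC$. Theorems \ref{theorem1.3} and \ref{theorem1.4} are upper bounds for this density.

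It suffices to treat configurations defined over a number field. To see this, adjoin to $\Qbar$ all of the coordinates, slopes and intercepts, together with the inverses of the slopes and of all non-zero differences of these numbers. By the Nullstellensatz, the resulting algebra has a homomorphism to $\Qbar$ fixing $\Qbar$. This keeps points and lines distinct and preserves incidences. It also fixes algebraic slopes, and does not increase the rank of the group generated by the slopes.

We call $\calC$ {\it extremal} when $e>0$ and no configuration obtained by deleting points and lines has greater density. Any configuration with $e>0$ contains an extremal one that is at least as dense. The incidence graphs that arise are the $\alp$-maximal graphs of Tomon \cite{Tom}, and the lemmata of this section are simple forms of their expansion properties.

\begin{lemma}\label{lemma2.1}
In an extremal configuration, every point and every line takes part in at least $e/v=D(\calC)v^\eps$ incidences.
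\end{lemma}

\begin{proof} After one point or line is deleted, there remain at most $e(1-1/v)^{1+\eps}\le e-e/v$ incidences.
\end{proof}

By a {\it random step} we mean a triple $(p,\ell,p')$, where $(p,\ell)$ is a uniformly random incidence, and $p'$ is then chosen uniformly from the points of $\calP$ on $\ell$. Its distribution is symmetric in $p$ and $p'$. We write $\nu$ for the distribution of $p$. In an extremal configuration, each point satisfies
\begin{equation}\label{2.1}
1/v\le\nu(p)\le v/e.
\end{equation}

\begin{lemma}\label{lemma2.2}
Let $\calC$ be extremal, let $0<\tet\le1$, and partition $\calP$ into cells of at most $\tet v$ points. Let $q(\ell)$ be the largest proportion of the points on $\ell$ that lie in a single cell. Then the line of a random step satisfies $\dbE q(\ell)\le48\tet^\eps$.
\end{lemma}

\begin{proof} Necessarily $\tet v\ge1$. Merge the cells greedily into at most $1+1/\tet$ groups, each of at most $2\tet v$ points. Assign each line to the group containing its most popular cell. Split the lines assigned to each group into batches of $\lceil\tet v\rceil$, allowing one incomplete batch per group. There are at most $3/\tet$ batches in all. A batch and its group together have at most $4\tet v$ members, and so by extremality they span at most $16\tet^{1+\eps}e$ incidences. Summing over the batches gives $e\,\dbE q(\ell)\le48\tet^\eps e$.
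\end{proof}

\begin{lemma}\label{lemma2.3}
Let $\calC$ be extremal, and suppose that $S\subset\calP$ satisfies $\bet\le\nu(S)\le1-\bet$, where $\bet>0$. Then a random step satisfies $\dbP(p\in S,\ p'\notin S)\ge\eps\bet/4$.
\end{lemma}

\begin{proof} Denote the probability by $\ome$. We may suppose that $\ome\le\bet/4$. Split $\calC$ in two by attaching each line to whichever of $S$ and $\calP\setminus S$ contains more of its points, breaking ties arbitrarily. Since $\min\{t,1-t\}\le2t(1-t)$ for $0\le t\le1$, at most $2\ome e$ incidences are lost. Each part therefore retains at least $\bet e/2$ incidences. If the parts have $\lambda v$ and $(1-\lambda)v$ members, then extremality shows first that $\min\{\lambda,1-\lambda\}\ge\bet/2$, and then that
$$1-2\ome\le\lambda^{1+\eps}+(1-\lambda)^{1+\eps}\le(1-\bet/2)^\eps\le1-\eps\bet/2.$$
This is the required bound.
\end{proof}

\section{Slopes of small height}
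In this section we prove Theorem \ref{theorem1.4}. Given a number field $K$, we let $\sig$ be a uniformly random embedding of $K$ into $\dbC$, and write $\dbE_\sig$ for the corresponding average. Put $\chi(z)=z/|z|$. We use the standard relations $h(\alp\alp')\le h(\alp)+h(\alp')$ and $h(1/\alp)=h(\alp)$, and also
\begin{equation}\label{3.1}
\dbE_\sig\bigl|\log|\sig\alp|\bigr|\le2h(\alp)\qquad(\alp\in K^\times),
\end{equation}
in which equality holds when $\alp$ is a unit. Our one substantial arithmetic input is the following.

\begin{lemma}\label{lemma3.1}
For each $\rho>0$ there are a number $\del>0$ and a finite set $Z\subset\Qbar$, both independent of $K$, such that $|\dbE_\sig\chi(\sig\alp)|\le\rho$ whenever $\alp\in K^\times\setminus Z$ and $h(\alp)\le\del$.
\end{lemma}

\begin{proof} Bilu's theorem \cite{Bil} states that, along any sequence of distinct non-zero algebraic numbers with heights tending to $0$, the uniform measures on the sets of conjugates converge weakly to the uniform measure on $\dbT$. The averages of $\chi$ then tend to $0$. A failure of the lemma would supply a sequence for which they do not.
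\end{proof}

The familiar duality argument of Hal\'asz and Montgomery now shows that a bounded function correlates with few numbers of small height.

\begin{lemma}\label{lemma3.2}
For each $\rho>0$ there are positive numbers $\del$ and $J$, independent of $K$, with the following property. If $|F(\sig)|\le1$ for all $\sig$, then at most $J$ elements $\alp\in K^\times$ satisfy both $h(\alp)\le\del$ and $|\dbE_\sig F(\sig)\chi(\sig\alp)|\ge\rho$.
\end{lemma}

\begin{proof} Let $\alp_1,\ldots,\alp_t$ be distinct such elements. By Cauchy's inequality, and Lemma \ref{lemma3.1} with $\rho^2/2$ in place of $\rho$, we have for small enough $\del$ that
$$(t\rho)^2\le\sum_{i,j}|\dbE_\sig\chi(\sig(\alp_i/\alp_j))|\le t|Z|+t^2\rho^2/2.$$
Hence $t\le2|Z|/\rho^2$.
\end{proof}

For the rest of this section, we suppose that Theorem \ref{theorem1.4} fails for some $\eps$. Then for each natural number $n$ there is an extremal configuration, defined over a number field, with density at least $n$ and with all slopes of height at most $1/n$. We suppress the dependence on $n$. The notation $o(1)$ refers to the limit $n\to\infty$, with all parameters not attached to the configuration held fixed. By Lemma \ref{lemma2.1}, each point lies on at least $nv^\eps$ lines, and these lines have distinct slopes. In particular $v\to\infty$. We write $\gam_\ell$ for the slope of $\ell$, and $\dbE_{\ell\ni p}$ for the average over the lines through $p$.

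\begin{lemma}\label{lemma3.3}
Let $\phi$ be a continuous function on $\dbT$. Then, uniformly in $p\in\calP$,
$$\dbE_\sig\sup_{z\in\dbT}\Bigl|\dbE_{\ell\ni p}\,\phi(z\chi(\sig\gam_\ell))-\int_\dbT\phi\Bigr|=o(1).$$
\end{lemma}

\begin{proof} By uniform approximation, it is enough to take $\phi(z)=z^m$ with $m\ne0$. Fix $\rho>0$. Given $\ell'$, at most $|m||Z|$ lines $\ell$ through $p$ satisfy $(\gam_\ell/\gam_{\ell'})^m\in Z$. For large $n$, Lemma \ref{lemma3.1} therefore gives
$$\dbE_\sig|\dbE_{\ell\ni p}\,\chi(\sig\gam_\ell)^m|^2\le\rho+|m||Z|/n.$$
Since $\rho$ is arbitrary, the lemma follows.
\end{proof}

We show next that, in almost every embedding, the steps have a well-defined length scale. Here $\sig$ is independent of the random step, and $x$ and $x'$ are the first coordinates of $p$ and $p'$.

\begin{lemma}\label{lemma3.4}
Let $0<\bet<\frac12$. There are a number $M=M(\bet,\eps)\ge1$ and positive numbers $R_\sig$ with the following property. Let $Q_\sig(\ell)$ be the largest proportion of the points $(x,y)$ of $\calP$ on $\ell$ for which $\sig x$ lies in one closed disc of radius $R_\sig/M$. Then
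$$\dbP(|\sig(x-x')|>MR_\sig)\le2\bet+o(1)\quad\text{and}\quad\dbE Q_\sig(\ell)\le800\bet^\eps+o(1).$$
\end{lemma}

\begin{proof} Let $T$ be large, and call $\ell$ {\it tame} when $\frac12\le|\sig\gam_\ell|\le2$. For each point $p$, consider the largest proportion of the lines through $p$ that are tame and have $\sig\gam_\ell$ in one disc of radius $12/(T-1)$. Let $\ome_\sig$ be the $\nu$-average of this proportion, plus the probability that the line of a random step is not tame. The tame slopes in such a disc have their arguments in an arc of length $O(1/T)$. Hence, by (\ref{3.1}) and Lemma \ref{lemma3.3}, we may fix $T=T(\bet,\eps)$ so that $\ome_\sig\le\eps\bet/8$ for all but a proportion $o(1)$ of the embeddings. For the exceptional embeddings, put $R_\sig=1$.

Fix any other $\sig$, and identify the configuration with its image in $\dbC^2$. Let $B(z,t)$ denote a closed ball in the norm $\max\{|x|,|y|\}$. Suppose that $(x',y')\notin B(z,Tt)$ is joined to points $(x_i,y_i)\in B(z,t)$ by tame lines of slope $\gam_i$ $(i=1,2)$. Then $|x'-x_1|\ge(T-1)t/2$, whereas
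$$|(\gam_1-\gam_2)(x'-x_1)|=|(y_2-y_1)-\gam_2(x_2-x_1)|\le6t.$$
Thus $|\gam_1-\gam_2|\le12/(T-1)$, and on conditioning on $p'$ we see that
$$\dbP(p\in B(z,t),\ p'\notin B(z,Tt))\le\ome_\sig\le\eps\bet/8.$$
Comparing this with Lemma \ref{lemma2.3}, we find that whenever $\bet\le\nu(B(z,t))\le1-\bet$, one has $\nu(B(z,Tt))\ge\nu(B(z,t))+\eps\bet/8$. Put $M_0=T^{\lceil8/(\eps\bet)\rceil}$. By iteration,
\begin{equation}\label{3.2}
\nu(B(z,t))\ge\bet\quad\text{implies}\quad\nu(B(z,M_0t))>1-\bet.
\end{equation}

Take $M=8M_0$, and let $R_\sig$ be the least radius of a ball of measure at least $\frac12$. This is positive for large $n$, by (\ref{2.1}). By (\ref{3.2}), some ball of radius $M_0R_\sig$ contains both $p$ and $p'$ with probability at least $1-2\bet$. This gives the first estimate.

It also follows from (\ref{3.2}) that every ball of radius less than $R_\sig/M_0$ has measure less than $\bet$. By (\ref{2.1}), such a ball contains at most $\bet v$ points. Partition $\dbC^2=\dbR^4$ into half-open cubes of side $R_\sig/(2M_0)$. Each lies in such a ball, so that Lemma \ref{lemma2.2} applies with $\tet=\bet$. The portion of a tame line lying above a disc of radius $R_\sig/M$ meets at most $16$ cubes. Hence the mean of $Q_\sig(\ell)$ is at most $16\cdot48\bet^\eps+\ome_\sig\le800\bet^\eps$, and the second estimate follows.
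\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.4}]
Put $k=\lceil2/\eps\rceil$, and fix $\bet>0$ so small that
\begin{equation}\label{3.3}
2^k(800\bet^\eps+2k\bet)\le\tfrac14.
\end{equation}
Take $M$ and $R_\sig$ from Lemma \ref{lemma3.4}, and put $\tau=(2k(k+2)M^2)^{-1}$. Fix a continuous function $\phi\ge0$ on $\dbT$, with integral $1$, such that $\phi(\overline z)=\phi(z)$, and $\phi(z)=0$ for $|z-1|>\tau$.

Independently of $\sig$, let
$$\ell_0,\ p_1,\ \ell_1,\ p_2,\ \ldots,\ p_k,\ \ell_k,\ p_{k+1}$$
be the stationary simple random walk on the incidence graph. This walk is reversible, and each triple $(p_i,\ell_i,p_{i+1})$ is a random step. Write $p_i=(x_i,y_i)$, let $\ell_i$ have equation $y=\gam_ix+b_i$, and put $u_i=\gam_i/\gam_{i-1}$. Define
$$\Delta_j=y_{j+1}-\gam_0x_{j+1}-b_0=\sum_{i=1}^j(\gam_i-\gam_0)(x_{i+1}-x_i).$$
Let $F(\sig)$ be $1$ when $|\sig\Delta_k|\le R_\sig/(2M)$, and $0$ otherwise. It is important that the function $F$ depends on the walk only through $\ell_0$ and $p_{k+1}$. For each $\bfs\in\{1,-1\}^k$, put
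$$w_i=\phi(s_i\chi(\sig u_i)),\qquad W_\bfs=w_1\cdots w_k,\qquad S_\bfs=\dbE_\sig(FW_\bfs).$$
Thus $S_\bfs$ is a non-negative function of the walk. We shall show that it is large on average when $\bfs=\mathbf1=(1,\ldots,1)$, and small on average otherwise.

We begin by removing weights. Given $\sig$ and the walk up to $p_i$, the line $\ell_i$ is uniform among those through $p_i$. By Lemma \ref{lemma3.3}, the conditional mean of $w_i$ therefore differs from $1$ by $o(1)$ in $L^1$. Applying this observation to $w_k,\ldots,w_{j+1}$ in turn, we obtain
\begin{equation}\label{3.4}
\dbE(gW_\bfs)=\dbE(gw_1\cdots w_j)+o(1)
\end{equation}
whenever $0\le g\le1$ and $g$ depends only on $\sig$ and the walk up to $p_{j+1}$. By reversibility, we may treat $w_1,\ldots,w_j$ in the same way from the other end. Thus
\begin{equation}\label{3.5}
\dbE(gw_1\cdots w_j)=\dbE g+o(1)
\end{equation}
whenever $0\le g\le 1$ and $g$ depends only on $\sig$ and $(p_j,\ell_j,p_{j+1})$.

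Call the $i$-th step {\it long} when $|\sig(x_{i+1}-x_i)|>MR_\sig$. By (\ref{3.4}), (\ref{3.5}) and Lemma \ref{lemma3.4}, the event that some step is long contributes at most $2k\bet+o(1)$ to $\dbE W_\bfs=1+o(1)$. By (\ref{3.1}), the event that $\bigl||\sig\gam_i|-1\bigr|>\tau$ for some $i$ contributes $o(1)$. Outside these two events, and wherever $W_\bfs\ne0$, we have
\begin{equation}\label{3.6}
|\sig\gam_i-s_1\cdots s_i\,\sig\gam_0|\le(k+2)\tau\qquad(1\le i\le k).
\end{equation}
The terms of $\sig\Delta_k$ with $s_1\cdots s_i=1$ then have total modulus at most $k(k+2)\tau MR_\sig=R_\sig/(2M)$. When $\bfs=\mathbf1$ this accounts for every term, so that $F=1$. Hence
\begin{equation}\label{3.7}
\dbE S_{\mathbf1}\ge1-2k\bet-o(1).
\end{equation}

When $\bfs\ne\mathbf1$, let $j$ be the last index with $s_1\cdots s_j=-1$. Outside the same two events, the relation $FW_\bfs\ne0$ implies through (\ref{3.6}) that
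$$|\sig(\gam_j-\gam_0)|\ge1\quad\text{and}\quad|\sig\Delta_j|\le R_\sig/M.$$
Let $g$ be the indicator of this pair of inequalities. Given $\sig$ and the walk up to $\ell_j$, which determine $w_1,\ldots,w_j$, the inequalities confine $\sig x_{j+1}$ to a disc of radius $R_\sig/M$. Their conditional probability is thus at most $Q_\sig(\ell_j)$. By (\ref{3.4}) and (\ref{3.5}),
$$\dbE(gW_\bfs)\le\dbE(Q_\sig(\ell_j)w_1\cdots w_j)+o(1)=\dbE Q_\sig(\ell_j)+o(1).$$
Lemma \ref{lemma3.4} now gives $\dbE S_\bfs\le800\bet^\eps+2k\bet+o(1)$. In view of (\ref{3.3}) and (\ref{3.7}), we conclude that for large $n$ one has
\begin{equation}\label{3.8}
\dbE\Bigl(S_{\mathbf1}-\sum_{\bfs\ne\mathbf1}S_\bfs\Bigr)\ge\tfrac12.
\end{equation}

Next we expand the weight in characters. Choose a trigonometric polynomial $\sum_{\bfm\in\calM}a_\bfm\bfz^\bfm$, with $\calM\subset\dbZ^k$ finite, that approximates $\phi(z_1)\cdots\phi(z_k)$ on $\dbT^k$ to within $\frac1{20}$. Put $\rho=(20\sum|a_\bfm|)^{-1}$. These choices do not depend on $n$. Writing
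$$c_\bfm=\dbE_\sig F(\sig)\chi(\sig\bfu^\bfm),\qquad\bfu^\bfm=u_1^{m_1}\cdots u_k^{m_k},$$
we have $|S_\bfs-\sum a_\bfm\bfs^\bfm c_\bfm|\le\frac1{20}$ for every $\bfs$.

Call the walk {\it legible} when the vectors $\bfm\in\calM$ with $|c_\bfm|\ge\rho$ span $\dbF_2^k$ on reduction modulo $2$. If it is not legible, then there is some $\bfs\ne\mathbf1$ with $\bfs^\bfm=1$ for all of these vectors, and therefore
$$|S_{\mathbf1}-S_\bfs|\le\tfrac2{20}+2\rho\sum|a_\bfm|=\tfrac15.$$
So the expression averaged in (\ref{3.8}) is at most $\frac15$ for walks that are not legible, and it never exceeds $(\max\phi)^k$. It follows that
\begin{equation}\label{3.9}
\dbP(\text{the walk is legible})\ge\tfrac3{10}(\max\phi)^{-k}.
\end{equation}

On the other hand, fix $\ell_0$ and $p_{k+1}$, and with them the function $F$. The numbers $\bfu^\bfm$ with $\bfm\in\calM$ have height $o(1)$. By Lemma \ref{lemma3.2}, those with $|c_\bfm|\ge\rho$ belong to a set of $O_\eps(1)$ numbers determined by $F$. For a legible walk, this applies to $k$ vectors from $\calM$ forming a matrix of odd, and so non-zero, determinant. The corresponding $k$ monomials determine $(u_1,\ldots,u_k)$ up to a number of choices equal to the modulus of that determinant. Hence there are $O_\eps(1)$ possibilities for $(\gam_1,\ldots,\gam_k)$.

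Now let $p_{k+1}$ vary. The legible walks starting from $\ell_0$ have only $O_\eps(v)$ sequences of slopes among them. Each point lies on at least $v^\eps$ lines with distinct slopes, so that, given $\ell_0$, any one sequence occurs with probability at most $v^{-\eps k}\le v^{-2}$. The walk is therefore legible with probability $O_\eps(1/v)=o(1)$. This contradicts (\ref{3.9}), and proves the theorem.
\end{proof}

\section{Slopes in groups of finite rank}
We deduce Theorem \ref{theorem1.3} by making the slopes nearly equal in absolute value at $O(r+1)$ places, losing a constant factor of density each time. Paying a constant for each prime is a device of Chang \cite{Cha2003}, developed by P\'alv\"olgyi and Zhelezov \cite{PZ}, in the setting of energies of sets of integers. We need a version for incidences that also applies at the infinite places.

In the next two lemmata, $K$ is a number field, and $|\cdot|$ is either a non-archimedean absolute value on $K$, or the modulus in a complex embedding. Put
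$$\calA(z,t)=\{w:t/2\le|w-z|\le2t\}\quad\text{and}\quad\calA^*(z,t)=\{w:t/4\le|w-z|\le4t\}.$$

\begin{lemma}\label{lemma4.1}
There is an absolute constant $C_0$ with the following property. Any finite list of elements of $K$, possibly with repetitions, can be ordered so that, for all $z\in K$ and $t>0$, the entries in $\calA(z,t)$ are covered by at most $C_0$ runs of consecutive entries, each run lying in $\calA^*(z,t)$.
\end{lemma}

\begin{proof} If any two sets in a family are nested or disjoint, then the list can be ordered so that the entries in each set are consecutive. In the non-archimedean case we apply this remark to the open and closed balls. Then $\calA(z,t)$, being one ball with another removed, gives at most two runs. In the archimedean case we apply it to the half-open dyadic squares. Of the squares with side in $(t/16,t/8]$, boundedly many meet $\calA(z,t)$, and these lie in $\calA^*(z,t)$.
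\end{proof}

\begin{lemma}\label{lemma4.2}
There is a number $C_1=C_1(\eps)\ge1$ such that every configuration $\calC$ over $K$ with $D(\calC)\ge C_1$ contains a configuration, of density at least $D(\calC)/C_1$, in which $\lfloor\log_2|\gam|\rfloor$ is the same for all slopes $\gam$.
\end{lemma}

\begin{proof} We may suppose that $\calC$ is extremal. Put $\lambda=1/(20C_0)$, and choose $\tet>0$ with $48\tet^\eps\le\lambda/4$. If $C_1$ is large, then Lemma \ref{lemma2.1} shows that $\tet v\ge1$, and that each line contains at least $20$ points.

Order $\calP$ by applying Lemma \ref{lemma4.1} to the first coordinates, and cut it into consecutive blocks of $\lfloor\tet v\rfloor$ points, the last block perhaps being shorter. Form a second partition in the same way from the second coordinates. Call a line {\it spread} when every block of either partition contains a proportion less than $\lambda$ of its points. By Lemma \ref{lemma2.2} and Markov's inequality, the spread lines carry at least $e/2$ incidences.

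Consider a spread line $\ell$, of slope $\gam$, containing $n$ points. For $p=(x,y)$ on $\ell$, let $f(p)$ be the maximum over $t$ of the proportion of these points with first coordinate in $\calA(x,t)$. The two longest sides of a triangle are within a factor $2$ of each other. So at least a third of the ordered triples of distinct points on $\ell$ have first coordinates satisfying $x''\in\calA(x,|x'-x|)$. The mean of $f(p)$ is consequently at least $(n-2)/(3n)\ge\frac3{10}$, whence $f(p)\ge\frac1{10}$ for at least a fifth of the points on $\ell$. We {\it mark} the corresponding incidences. In total, at least $e/10$ incidences are marked.

Let $(p,\ell)$ be marked, and let $t$ attain the maximum defining $f(p)$. One of the runs supplied by Lemma \ref{lemma4.1} contains a proportion at least $2\lambda$ of the points on $\ell$. Since $\ell$ is spread, this run meets at least three blocks, and so contains a complete block. Hence at least $\tet v/2$ points of $\calP$ have first coordinate in $\calA^*(x,t)$. A point of $\ell$ with first coordinate in $\calA(x,t)$ has second coordinate in $\calA(y,|\gam|t)$. In the same way, therefore, at least $\tet v/2$ points of $\calP$ have second coordinate in $\calA^*(y,|\gam|t)$.

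A given element of $K$ lies in $\calA^*(x,t)$ for at most five values of $\lfloor\log_2t\rfloor$. Once $p$ is fixed, there are thus at most $10/\tet$ possibilities for each of $\lfloor\log_2t\rfloor$ and $\lfloor\log_2(|\gam|t)\rfloor$. So $\lfloor\log_2|\gam|\rfloor$ takes at most $J=200/\tet^2$ values among the marked incidences at $p$.

Let $\calC_j$ consist of the lines with $\lfloor\log_2|\gam|\rfloor=j$, and the points having a marked incidence with one of them. Together, these configurations have at most $Jv$ members, counted with multiplicity, and at least $e/10$ incidences. One of them therefore has density at least $D(\calC)/(10J^{1+\eps})$.
\end{proof}

The degree of $K$ may be arbitrarily large. To select a small number of embeddings, we use the sparsification theorem of Batson, Spielman and Srivastava.

\begin{lemma}\label{lemma4.3}
Let $\Gam\subset K^\times$ be a group of rank at most $r$. Then there is a set $\Sigma$ of at most $4r+4$ embeddings of $K$ such that, for every $u\in\Gam$,
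$$\dbE_\sig\bigl|\log|\sig u|\bigr|\le3\max_{\sig\in\Sigma}\bigl|\log|\sig u|\bigr|.$$
\end{lemma}

\begin{proof} Let $V$ be a space of real functions on a finite probability space. By \cite[Theorem 3.1]{BSS} with $d=4$, there are non-negative weights $\lambda_\sig$, at most $4\dim V$ of them non-zero, such that
$$\dbE f^2\le\sum_\sig\lambda_\sig f(\sig)^2\le9\,\dbE f^2\qquad(f\in V).$$
Take $V$ to be spanned by the constant function $1$ and the functions $\sig\mapsto\log|\sig u|$ with $u\in\Gam$, and let $\Sigma$ be the support of the weights. The choice $f=1$ gives $\sum\lambda_\sig\le9$. Hence $\dbE f^2\le9\max_\Sigma f^2$ for all $f\in V$, and the lemma follows from Cauchy's inequality.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
Let $\del$ and $C_2\ge1$ be constants for which Theorem \ref{theorem1.4} holds, and put $C_3=C_1\lceil2/\del\rceil$. Let $\calC$ be defined over a number field $K$, with slopes generating a group $\Gam$ of rank at most $r$. We suppose that $D(\calC)>C_2C_3^{5r+5}$, and seek a contradiction.

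The valuations $\operatorname{ord}_{\mathfrak p}$ of $K$ span a space of functions on $\Gam$ of dimension at most $r$. Choose at most $r$ of them spanning this space, and apply Lemma \ref{lemma4.2} to each in turn, with $|z|=2^{-\operatorname{ord}_{\mathfrak p}z}$. In the configuration that remains, the ratio of any two slopes is a unit.

Next apply Lemma \ref{lemma4.2} to each $\sig$ in the set $\Sigma$ of Lemma \ref{lemma4.3}. After each application, the numbers $\log|\sig\gam|$ lie in an interval of length less than $1$. Divide it into $\lceil2/\del\rceil$ equal parts, and retain only the lines belonging to the part with most incidences.

There are at most $5r+4$ stages altogether, each dividing the density by at most $C_3$. Thus Lemma \ref{lemma4.2} is applicable throughout, and the final density exceeds $C_2$. Let $\gam_0$ be one of the surviving slopes. For every surviving slope $\gam$, the case of equality in (\ref{3.1}) combines with Lemma \ref{lemma4.3} to give
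$$h(\gam/\gam_0)=\tfrac12\dbE_\sig\bigl|\log|\sig(\gam/\gam_0)|\bigr|\le\tfrac34\del.$$
The map $(x,y)\mapsto(x,y/\gam_0)$ now produces a configuration contradicting Theorem \ref{theorem1.4}. We may therefore take $C=C_2C_3^5$.
\end{proof}

\section{Sums and products}
It remains to derive the three sum-product estimates. The first uses a variant of the configuration of Elekes \cite{Ele}.

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Let $C_4$ be the constant of Theorem \ref{theorem1.3}, and take $C=4C_4$. Let $S$ be the set of sums $s$ with $r_{A+B}(s)>\Lambda$, and let $\Pi$ be the number of pairs $(a,b)$ with $a+b\in S$. Then $|S|\le\Pi/\Lambda$.

Take $\calP=(A\cdot G)\times B$, and let $\calL$ consist of the lines $y=s-x/\gam$ with $s\in S$ and $\gam\in G$. Their slopes lie in a group of rank $r$, and $|\calP|+|\calL|\le2|A||B||G|$. Each triple $(a,b,\gam)$ with $a+b\in S$ gives a different incidence, at the point $(a\gam,b)$. Theorem \ref{theorem1.3} therefore yields
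$$\Pi|G|\le\tfrac12\Lambda\bigl(|A\cdot G||B|+|G|\Pi/\Lambda\bigr),$$
so that $\Pi\le\Lambda|B||A\cdot G|/|G|$. If $|A\cdot G|/|G|<|A|/(2\Lambda)$, then $\Pi<\frac12|A||B|$, and the remaining pairs have at least $|A||B|/(2\Lambda)$ distinct sums. This proves (\ref{1.3}).
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
Let $A_1,\ldots,A_J$ be the non-empty intersections of $A$ with cosets of $\Gam$. Apply (\ref{1.3}) with $\eps/3$ in place of $\eps$, with $B=A$, and with $G$ a dilate of $A_j$ lying in $\Gam$. Put $L=C^{r+1}|A|^\eps$, for a suitable $C=C(\eps)$. We find that either $|A+A|\ge|A|^2/L$, or else $|A\cdot A_j|\ge|A||A_j|/L$ for every $j$. No number belongs to more than $\mu(A,\Gam)$ of the sets $A\cdot A_j$. In the second case, therefore,
$$\mu(A,\Gam)|A\cdot A|\ge\sum_{j=1}^J|A\cdot A_j|\ge|A|^2/L,$$
as required.
\end{proof}

For the last theorem we must find a group of small rank. This is supplied by the following result of Gowers, Green, Manners and Tao \cite[Theorem 1.3]{GGMT}.

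\begin{lemma}\label{lemma5.1}
There is an absolute constant $c_0$ with the following property. If $L\ge2$, and $X\subset\dbZ^d$ is a finite set with $|X+X|\le L|X|$, then $X$ has a subset $X'$ with $|X'|\ge L^{-c_0}|X|$ whose affine span has dimension at most $c_0\log L$.
\end{lemma}

\begin{proof}[The proof of Theorem \ref{theorem1.5}]
Write $N=|A|$, let $t$ be an integer that is large in terms of $\eps$ and $m$, and put $\del=2^{-t}$ and $L=N^{2/t}$. By Pl\"unnecke's inequality (see \cite{Pet}), the $j$-fold product set of $Y$ has at most $N^{1+j\del}$ elements.

Let $\pi$ be the quotient map from the group generated by $Y$ onto its largest torsion-free quotient, which we identify with $\dbZ^d$. Let $X_i$ be the $2^i$-fold sum set of $\pi(Y)$. Since $|X_t|\le N^2$, there is some $i<t$ for which $X=X_i$ satisfies $|X+X|\le L|X|$. Take $X'$ as in Lemma \ref{lemma5.1}, and let $V$ be the linear span of $X'-X'$. The number of cosets of $V$ meeting $X$ is at most $|X+X'|/|X'|\le L^{c_0+1}$, and $X$ contains a translate of $\pi(Y)$. Hence $Y$ has a subset $G$, with $|G|\ge L^{-c_0-1}|Y|$, that generates a group of rank $r\le1+c_0\log L$. When $t$ is large, we have
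\begin{equation}\label{5.1}
|A\cdot G|/|G|\le N^{1+\del-\eps}L^{c_0+1}\le N^{1-\eps/2}.
\end{equation}

For $1\le j<m$, apply Theorem \ref{theorem1.1} with $B=jA$, and with $\eps/(4m(m+2))$ in place of $\eps$. We have $|A||B||G|\le N^{m+2}$ and $r\le1+(2c_0/t)\log N$. By taking first $t$ and then $N$ large, we ensure that $2\Lambda\le N^{\eps/(2m)}$. By (\ref{5.1}), the second quotient in (\ref{1.3}) is then smaller than $N/(2\Lambda)$. Consequently
$$|(j+1)A|\ge N^{1-\eps/(2m)}|jA|\qquad(1\le j<m),$$
and on multiplying these inequalities we obtain $|mA|\ge N^{m-\eps}$.
\end{proof}

\end{document}
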